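# Scattering by analytic convex obstacles at polylogarithmic, frequency-independent cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the surface field induced by a plane wave on an analytic convex obstacle can be evaluated to accuracy $\varepsilon$ in $\operatorname{polylog}(1/\varepsilon)$ operations, uniformly for all large wavenumbers. This holds for sound-soft and sound-hard obstacles in every dimension, and for perfect conductors in three dimensions. The curvature may vanish. We also give explicit approximation spaces that converge at a stretched-exponential rate, uniformly in the wavenumber. They extend the frequency-dependent change of variables of Ecevit and Eruslu.

## 1. Introduction

### 1.1 The problem

Let $K\subset\mathbb R^d$, $d\ge2$, be compact and convex, with nonempty interior and real-analytic boundary $\Gamma$. Let $\nu$ be the outward normal and $W=d\nu\ge0$ the shape operator. We do not assume $W>0$. For example, $x_1^4+x_2^4+x_3^4\le1$ is allowed.

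The total field $u=p\,e^{ik\alpha\cdot x}+u^s$, with $|\alpha|=|p|=1$, solves $(\Delta+k^2)u=0$ outside $K$. The field $u^s$ is radiating, and
$$\Pi u=0,\qquad \Pi^\perp(\partial_\nu u+\beta u)=0\quad\text{on }\Gamma,\qquad \Pi^\perp=I-\Pi. \tag{1}$$
We treat three classical problems together.

- *Sound-soft:* $u$ is scalar, $\Pi=1$, $\beta=0$.
- *Sound-hard:* $u$ is scalar, $\Pi=0$, $\beta=0$.
- *Perfect conductor:* $d=3$, $u$ is the electric field, $p\cdot\alpha=0$, $\Pi=I-\nu\nu^{\mathsf T}$ and $\beta=\operatorname{tr}W$. Then (1) says that $\nu\times u=0$ and $\operatorname{div}u=0$.

The unknown is the *envelope*
$$A(y)=e^{-ik\alpha\cdot y}\big(u(y),\,k^{-1}\nabla u(y)\big),\qquad y\in\Gamma .$$
It gives the surface current in each case. The question is whether $A$ can provably be computed to high accuracy at a cost independent of $k$.

### 1.2 Previous results

Bruno, Geuzaine, Monro and Reitich [3] proposed an algorithm with this aim, without a convergence proof. Three-dimensional schemes appear in [2, 11], and [4] is a survey. Rigorous $k$-explicit control of such envelopes, for acoustic and electromagnetic scattering in two and three dimensions, is Problem 1 in the list [5].

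For smooth obstacles, the rigorous numerical results known to me are two-dimensional and assume positive curvature.

- Domínguez, Graham and Smyshlyaev [6] need about $k^{1/9}$ unknowns. Kim [15] analyses quadrature for such schemes.
- Ecevit and Özen [9] and Ecevit and Eruslu [8] need $O(k^\epsilon)$ unknowns for every $\epsilon>0$.
- Ecevit [7] makes the number of unknowns independent of $k$ by building the leading asymptotic term into the equation. Anand et al. [1] treat the sound-hard case, assuming a coercive formulation.

These error bounds are of arbitrary algebraic order, with constants that are not controlled as the order grows. They rest on the expansion of Melrose and Taylor [17], which requires positive curvature, as does Lebeau's Gevrey theory [16]. Exponential convergence is known for convex polygons [13].

When rays graze to higher order, Wang and Williams [21] obtain leading-order approximations in low-regularity norms. Their theorem for wave trains assumes a $C^1$ shadow boundary, and they show that this assumption can fail.

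### 1.3 New results

Put $z=\alpha\cdot\nu$ and $X=\alpha-z\nu$. Parametrize $\Gamma$ near $y$ as a graph,
$$\Phi_y(x)=y+x-\varphi_y(x)\nu(y),\qquad x\in T_y\Gamma,$$
and define $z_j(y)$ by
$$z\big(\Phi_y(tX(y))\big)=\sum_{j\ge0}z_j(y)\,t^j .$$
By Lemma 2 below, there is $m=m(K)\ge1$ such that $z_0=z,z_1,\dots,z_m$ never vanish together. If $W>0$ we can take $m=1$.

Our change of variables is
$$\Theta_\kappa(y)=\big(y,\ \operatorname{arsinh}(\kappa z_0(y)),\dots,\operatorname{arsinh}(\kappa z_{m-1}(y))\big)\in\mathbb R^{d+m},\qquad\kappa\ge3 .$$
Let $\mathcal V(\kappa,L)$ consist of the functions $P\circ\Theta_\kappa$, where $P$ is piecewise polynomial of degree at most $L$ on the standard grid of half-open cubes of side $L^{-a}$. Then
$$\dim\mathcal V(\kappa,L)\le CL^C(\log\kappa)^m .$$

We count exact arithmetic operations and evaluations of elementary and Hankel functions. The obstacle is given by unit-cost routines that return a Taylor coefficient of $\varphi_y$, or the point of $\Gamma$ on a ray from a fixed interior point.

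There are constants $a,C,k_0$, depending only on $K$, such that the following hold for all three problems, all $\alpha$ and $p$, and all $k\ge k_0$.

**Theorem A (cost).** *For every $y\in\Gamma$ and $0<\varepsilon\le1/3$, one can compute $A(y)$ with error at most $\varepsilon$ in at most $C\log^C(1/\varepsilon)$ operations. If $k\ge C\log^C(1/\varepsilon)$, the algorithm solves one linear least-squares problem and uses only the Taylor polynomial of $\varphi_y$ of degree $O(\log(1/\varepsilon))$.*

**Theorem B (approximation).** *For all integers $L\ge C$, componentwise,*
$$\operatorname{dist}_{L^\infty(\Gamma)}\big(A,\mathcal V(k,L)\big)\le Ce^{-L/4},\qquad 
\operatorname{dist}_{L^2(\Gamma)}\big(A,\mathcal V(\min\{k,e^{3mL}\},L)\big)\le Ce^{-L/4}.$$
*In particular, $M$ degrees of freedom give $L^2$ error $C\exp(-M^{1/C})$, uniformly in $k$.*

Put $p^r=(\Pi^\perp-\Pi)p$ and $\alpha^r=\alpha-2z\nu$. The physical-optics envelope is $A^{\rm PO}=(p+p^r,\ i\,p\otimes\alpha+i\,p^r\otimes\alpha^r)$ where $z<0$, and $A^{\rm PO}=0$ where $z\ge0$.

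**Theorem C (Kirchhoff approximation).** *On $\Gamma$ we have $|A-A^{\rm PO}|\le C(1+k^{1/3}|z|)^{-1/2}$.*

To my knowledge, Theorems A and B are new even for positively curved obstacles in the plane, and Theorem C is new when the curvature vanishes.

There is a direct consequence for boundary elements. For sound-soft obstacles with $d=2,3$, the star-combined operator is coercive on $L^2(\Gamma)$ uniformly in $k$, and its norm is polynomially bounded [20]. By Céa's lemma and Theorem B, its Galerkin discretization in $e^{ik\alpha\cdot y}\mathcal V(k,L)$ gives $k^{-1}\partial_\nu u$ to $L^2$ accuracy $\varepsilon$ with $C\log^C(k/\varepsilon)$ unknowns.

The exponents are large and not optimized, and no claim about practical speed is made. Errors are absolute. We do not address the cost of evaluating the field away from $\Gamma$.

### 1.4 Method and conventions

The idea taken from [8] is to extract the incident phase and use polynomials in a $k$-dependent, essentially logarithmic variable matched to the boundary layer. We apply it to all the quantities $z_j$ that determine the layer, so no regularity of the shadow boundary is needed.

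In place of the Melrose–Taylor expansion we use complex scaling up to the boundary, which comes from resonance theory [12, 19, 14]. It turns the parabolic equation of Leontovich and Fock [10] into a dissipative heat equation. This leads to an exponentially accurate form of Fock's principle of the local field (Proposition 8).

Throughout, $s=d+2$, $\sigma=e^{i\pi/4}$, and $k$ is large. Constants $C,c>0$ depend only on $K$.

## 2. Complex scaling and stability

We use the standard regularity theory of elliptic boundary problems [18, Ch. 6]: $H^{j+2}$ estimates, and analyticity up to an analytic boundary with constants controlled by the analytic bounds on the problem. In a frame that diagonalizes $\Pi$, our systems have scalar principal part and a Dirichlet or Robin condition on each component. So this theory applies.

In the coordinates $y+\zeta\nu(y)$, put $J=\det(I+\zeta W)$ and $G=(I+\zeta W)^{-2}$. Then
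$$J^{1/2}\Delta J^{-1/2}=\partial_\zeta^2+\operatorname{div}G\nabla-Q,$$
where $\operatorname{div}$ and $\nabla$ act on $\Gamma$, and $Q(y,\zeta)$ is analytic and independent of $k$.

Set $\zeta=\sigma n$ with $0\le n\le n_0$, and $\beta_1=\beta-\frac12\operatorname{tr}W$. Define
$$\mathcal L=-\partial_n^2-i(\operatorname{div}+ikX\cdot)\,G\,(\nabla+ikX)-ik^2+iQ, \tag{2}$$
$$\mathcal Bv=\big(\Pi v,\ \Pi^\perp(\bar\sigma\partial_nv+\beta_1v)\big)\big|_{n=0}.$$
Fix a smooth cutoff $\theta(n)$ that equals $1$ on $[0,n_0/2]$ and $0$ near $n_0$.

**Lemma 1.** *The following hold if $n_0=n_0(K)$ is small.*

*(a) If $v$ is smooth on $\Gamma\times[0,n_0]$ and vanishes near $n=n_0$, then*
$$\|v\|_{C^1}\le k^C\big(\|\mathcal Lv\|_{C^s}+\|\mathcal Bv\|_{C^s}\big).$$

*(b) Let $\tilde u$ be a radiating solution that is analytic up to $\Gamma$. Then*
$$v(y,n)=e^{-ik\alpha\cdot y}J^{1/2}\,\tilde u(y+\sigma n\nu(y)) \tag{3}$$
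*is defined by analytic continuation and satisfies $\mathcal Lv=0$. Moreover, $\mathcal N=\sup_\Gamma(|\tilde u|+|\nabla \tilde u|)$, with the full gradient, satisfies*
$$\|\mathcal L(\theta v)\|_{C^s}\le k^Ce^{-ck}\mathcal N,\qquad \mathcal N\le k^C\|\mathcal Bv\|_{C^s}.$$

*Proof.* (a) If $\mathcal Bv=(g_1,g_2)$, subtract $\theta(n)(g_1+\sigma ng_2)$. So we may assume $\mathcal Bv=0$. The function $h=e^{ik\alpha\cdot y}v$ solves
$$-h_{nn}-i\operatorname{div}G\nabla h-ik^2h+iQh=\phi,\qquad \phi=e^{ik\alpha\cdot y}\mathcal Lv .$$
Since $W\ge0$, the matrix $iG$ is diagonal in a real orthonormal basis, with eigenvalues in the closed first quadrant. Pairing with $h$ and taking real parts gives, in $L^2$ norms,
$$\|h_n\|^2\le\|\phi\|\,\|h\|+C\|h\|^2+C\|h|_{n=0}\|^2 .$$
We have $\|h\|\le n_0\|h_n\|$ and $\|h|_{n=0}\|^2\le n_0\|h_n\|^2$. Hence $\|h\|\le C\|\phi\|$ for small $n_0$.

The operator multiplied by $\bar\sigma$ is strongly elliptic. Therefore $\|h\|_{H^{j+2}}\le C(\|\phi\|_{H^j}+k^2\|h\|_{H^j})$ for $j\le d$. Iterating and using Sobolev embedding proves (a).

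(b) Green's formula expresses $\tilde u$ through its Cauchy data and the kernel
$$\tfrac i4\big(k/(2\pi\omega)\big)^{d/2-1}H^{(1)}_{d/2-1}(k\omega).$$
For a source $x\in\Gamma$ and the target $y+\zeta\nu(y)$,
$$\omega^2=|y-x|^2+2\zeta\,(y-x)\cdot\nu(y)+\zeta^2 .$$
By convexity, all three terms lie in the closed first quadrant when $0\le\arg\zeta\le\pi/4$. Hence $|\omega|\ge|\zeta|$, and the formula continues holomorphically to this sector. Near $\zeta=0$ it agrees with the Taylor series of $\tilde u$. So $v$ is smooth up to $n=0$, and $\mathcal Lv=0$ by continuation.

For $\zeta=\sigma n$ we have $\operatorname{Im}\omega^2\ge n^2$. Thus $\operatorname{Im}\omega\ge c$ for $n\ge n_0/2$, and the decay of the Hankel function gives the first bound. Part (a), applied to $\theta v$, now gives $\mathcal N\le k^C(\|\mathcal Bv\|_{C^s}+e^{-ck}\mathcal N)$. The last term is absorbed for large $k$. ∎

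Let $v^s$ be the function (3) for $\tilde u=u^s$. It satisfies
$$\mathcal Bv^s=-\big(\Pi p,\ \Pi^\perp(ikz+\beta)p\big),\qquad \|\mathcal L(\theta v^s)\|_{C^s}\le k^Ce^{-ck}. \tag{4}$$

## 3. Local scales and normal form

### 3.1 The width of the layer

**Lemma 2.** *There are $m\ge1$ and $c_0>0$ such that $\max_{0\le j\le m}|z_j(y)|\ge c_0$ for all $y$ and $\alpha$.*

*Proof.* Suppose all $z_j$ vanish at $(y,\alpha)$. Then $\alpha$ is tangent at $y$, and $\frac{d}{dt}\varphi_y(t\alpha)\equiv0$. So $\Gamma$ contains a segment. By analyticity it contains the whole line, which contradicts compactness. The claim follows by compactness of $\Gamma\times S^{d-1}$. ∎

Let $\ell=\ell(y)$ be the largest number such that
$$k\ell^{2m+1}\le1,\qquad kz_j^2\ell^{2j+1}\le1\quad(1\le j\le m),$$
and put $\delta=(k\ell)^{-1/2}$. The boundary layer is the region $|z|\lesssim\delta$. Directly from the definition,
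$$ck^{-1/3}\le\ell\le k^{-1/(2m+1)},\quad k^{-1/2}\le\delta\le Ck^{-1/3},\quad \ell^m\le\delta,\quad |z_j|\ell^j\le\delta\ \ (1\le j\le m). \tag{5}$$
One of the defining inequalities is an equality. With Lemma 2, this gives
$$\max_{1\le j\le m}|z_j|\ell^j\ge c\delta\qquad\text{if }|z|<c_0 . \tag{6}$$
Each defining constraint involves a single power of $\ell$. Hence, for small $\vartheta$,
$$\max_{1\le j\le m}|z_j(y')-z_j(y)|\,\ell(y)^j\le\vartheta\,\delta(y)\quad\Longrightarrow\quad \ell(y')/\ell(y)=1+O(\vartheta). \tag{7}$$

### 3.2 The operator in a chart

Fix a centre $y$, use the chart $\Phi_y$, and put $X_0=X(y)$. Let $U(x)$ be an analytic orthogonal matrix that makes $U^{\mathsf T}\Pi U$ constant and diagonal. We take $U=1$ in the scalar cases, and use Gram–Schmidt in the vector case. Substitute
$$v=e^{-\beta_1\zeta}\,U\,w .$$
Each component of $w$ then has a pure Dirichlet or Neumann condition.

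Since $\nabla z=WX$ and $|X|^2=1-z^2$,
$$1-GX\cdot X=z^2+2\zeta\,X\cdot\nabla z+O(\zeta^2),\qquad X\cdot\nabla z=WX\cdot X\ge0. \tag{8}$$
In the chart, the vector field $X$ equals $X_0-z\nu'$, where $\nu'$ is the projection of $\nu$ onto $T_y\Gamma$. Expanding (2), we find that the operator acting on $w$ is
$$-\partial_n^2+2kX_0\cdot\partial_x-ik^2\big(z^2+2\sigma n\,X_0\cdot\partial_xz\big)+\mathcal E .$$
Here $\mathcal E$ is a finite sum of terms of the forms
$$\partial_x^2,\quad \partial_x,\quad \partial_n,\quad kn\,\partial_x,\quad kz\,\partial_x,\quad 1,\quad k,\quad k^2n^2,\quad k^2nz. \tag{9}$$
Their matrix coefficients are independent of $k$. They are holomorphic and uniformly bounded on a fixed complex ball in $(x,n)$.

### 3.3 Rescaling

An integer $L$, the *level*, measures the accuracy. Put
$$R=L^{m+4},\qquad H=L^2R,\qquad F=L^{a_2}.$$
Until §6.3 we assume
$$L\ge L_0,\qquad k\ge L^{a_5}. \tag{10}$$
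Exponents $a_1,\dots,a_5$ and then $L_0$ are fixed, in this order, in §5. The constants $C,c$ in §§3–4 do not depend on them.

We rescale by $x=S\xi$ and $n=\lambda N$, where $\xi=(T,\xi')\in\mathbb R\times\mathbb R^{d-2}$ and $\lambda=1/(kZ)$. A scaling is *admissible* if it has one of the following types. Here $z,\ell,\delta$ are evaluated at $y$, and $\ell/2\le l\le2\ell$.

- **Type I:** $|z|\ge1/4$, $S=k^{-1/2}I$, and $|z|/2\le Z\le2|z|$.
- **Type II:** $F\delta\le|z|\le3/4$, $Z$ is as in type I, and $S=\operatorname{diag}(l|X_0|,k^{-1/2},\dots,k^{-1/2})$ in an orthonormal basis beginning with $X_0/|X_0|$.
- **Type III:** $|z|\le4F\delta$, $S$ is as in type II, and $Z=(kl)^{-1/2}$.

The *standard* scaling has type I if $|z|\ge1/2$, type III if $|z|\le2F\delta$, and type II otherwise. It uses $l=\ell$, and $Z=|z|$ in types I and II.

Put $f(\xi)=z(\Phi_y(S\xi))/Z$ and $Y=k\lambda^2X_0\cdot\partial_x$. In types II and III, $Y=(klZ^2)^{-1}\partial_T$. After multiplication by $\lambda^2$, the operator becomes
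$$\widehat{\mathcal L}=-\partial_N^2+2Y-if^2+2\bar\sigma N\,(Yf)+\lambda^2\mathcal E. \tag{11}$$
The boundary condition in (4) becomes $Bw=g$ at $N=0$. On Dirichlet components, $Bw=w$ and $g=-U^{\mathsf T}p$. On Neumann components, $Bw=\partial_Nw$ and $g=-\sigma(if+\lambda\beta)U^{\mathsf T}p$.

Let $\mathbb D$ be the closed complex polydisc of radius $LH$ in $(\xi,N)$. A *perturbation of size $\mu$* is a differential operator of order at most two whose coefficients are holomorphic and bounded by $\mu$ on $\mathbb D$. A *model operator* is one of
$$\mathcal M=-\partial_N^2+V,\qquad V=-if_0^2,\quad f_0\in\mathbb R,\quad \tfrac12\le|f_0|\le2, \tag{M1}$$
$$\mathcal M=2\partial_T-\partial_N^2+V,\qquad V=-i\psi(T)^2+2\bar\sigma N\,b(T). \tag{M2}$$
In (M2), $\psi$ and $b$ are real polynomials of degree at most $m$, with $b\ge0$ on $[-2R,2R]$ and $\max_{[-1,1]}b\ge c$.

**Lemma 3.** *We have $\widehat{\mathcal L}=\mathcal M+\mathcal R$, with the following bounds on $\mathbb D$.*

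- *In types I and II, $\mathcal M$ has the form (M1), $|g|\le C$, and $\mathcal R$ has size $L^C\delta/|z(y)|\le L^C/F$.*
- *In type III, $\mathcal M$ has the form (M2), $|V|+|g|\le L^CF^2$, and $\mathcal R$ has size $L^CF^2\sqrt\ell$.*

*Proof.* Put $\eta=\sqrt k\,\lambda=\sqrt\ell\,\delta/Z\le1$. Since $\|S^{-1}\|\le\sqrt k$, the terms (9) contribute coefficients to $\lambda^2\mathcal E$ of the respective orders
$$\eta^2,\quad\lambda\eta,\quad\lambda,\quad\eta^3N,\quad\eta f,\quad\lambda^2,\quad\eta^2,\quad\eta^4N^2,\quad\eta^2Nf .$$
All of these are $O(\eta(1+|N|+|f|)^2)$.

In type I, both $f-f(0)$ and the coefficients of $Y$ are $O(L^Ck^{-1/2})$ on $2\mathbb D$. Take $f_0=f(0)$.

In types II and III, (5) gives $l^{m+1}\le Ck^{-1/2}$. So Taylor's formula yields, on $2\mathbb D$,
$$f=\psi(T)+O(L^C\eta),\qquad \psi(T)=Z^{-1}\sum_{j=0}^m z_j(y)\,l^jT^j. \tag{12}$$
In type II it follows from (5) that $f-f(0)=O(L^C\delta/Z)$. Also $Y=O(\delta^2/Z^2)\,\partial_T$. This proves the first claim.

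In type III we have $Y=\partial_T$ and $|\psi|\le L^CF$. The inequality in (8) gives $\partial_Tf\ge-Cl|f|$ at real points. Hence $b=\psi'+L^CF\sqrt\ell$ is nonnegative on $[-2R,2R]$, for suitable $C$. By (6), $\max_{[-1,1]}b\ge c$. All remaining terms have the stated size. ∎

## 4. The local problem

In this section $D\ge LH$. Write $w\in\mathcal G(L,D)$ if $w$ is smooth and
$$|\partial^\gamma w|\le D^{1+|\gamma|}\qquad\text{for }|\gamma|\le L .$$
We use Ehrenpreis cutoffs. These are smooth functions $\chi$ that pass from $0$ to $1$ over a unit interval and satisfy $|\chi^{(j)}|\le(CL)^j$ for $j\le4L$. They are obtained by repeated convolution.

We need three facts about boxes whose sides lie between $1$ and $D$.

**(P1)** A polynomial $P$ of degree at most $D$ satisfies $\sup|P|\le D^C\|P\|_{L^2}$ and $\sup|\partial^\gamma P|\le(2D^2)^{|\gamma|}\sup|P|$. These are the inequalities of Nikolskii and Markov.

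**(P2)** If $w\in\mathcal G(L,D)$, there is a polynomial $P$ of degree at most $D^C$ with $\|w-P\|_{C^{s+2}}\le e^{-3L}$.

Indeed, by Jackson's theorem, tensor Chebyshev interpolation of degree $M\ge2L$ has uniform error at most $CD(\log M)^d(CD^2/M)^L$. Telescope over dyadic $M\ge D^5$ and use Markov's inequality.

**(P3)** The following operations map $\mathcal G(L,D)$ into $\mathcal G(L,D^C)$: multiplication by a cutoff, multiplication by a holomorphic function bounded by $D$, and composition with a real-analytic map whose holomorphic extension has derivative bounded by $D$. The last two bounds are required on a complex neighbourhood of radius one.

To see this for holomorphic factors and maps, replace $w$ by its Taylor polynomial of degree $L$ at the point in question. That polynomial is bounded by $CD$ on the polydisc of radius $1/D$. Now apply Cauchy's estimates. For cutoffs, use Leibniz's rule.

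Put $\Omega=[-R,R]^{d-1}\times[0,H]$.

**Lemma 4 (existence).** *Let $\mathcal M$ be a model operator and $g$ a holomorphic function, with $|V|,|g|\le D$ on $\mathbb D$. Let $\mathcal R$ be any perturbation of size $\mu\le D^{-8}$. Then there is $w\in\mathcal G(L,D^C)$ on $\Omega$, vanishing for $N\ge H-1$, such that*
$$Bw=g,\qquad\|(\mathcal M+\mathcal R)w\|_{C^s}\le D^Ce^{-3L}.$$
*For fixed $\mathcal M$, the function $w$ depends holomorphically on $(\mathcal R,g)$. It differs in $C^1$ by at most $\mu D^C$ from the function obtained for $\mathcal R=0$.*

*Proof.* Work on $[-2R,2R]^{d-1}\times[0,H]$. With $\Lambda=D^3$ and $r\le4L$, set
$$\|w\|_r=\max_{|\gamma|\le r}\Lambda^{-|\gamma|}\sup\,\cosh(N/R)\,|\partial^\gamma w| .$$
Suppose $h$ is holomorphic and bounded by $1$ on $\mathbb D$. Leibniz's rule and Cauchy's estimates give
$$\|hw\|_r\le(1-r/\Lambda)^{-d}\|w\|_r\le2\|w\|_r .$$
The terms in which $h$ is differentiated contribute at most $(2dr/\Lambda)\|w\|_r$. In particular,
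$$\|\mathcal Rw\|_{r-2}\le C\mu\Lambda^2\|w\|_r. \tag{13}$$

*Step 1: a right inverse of $\mathcal M$.* We define $w=\mathcal M^{-1}\phi$, with $Bw=0$, componentwise.

For (M1), integrate $\phi$ over $[0,H]$ against the kernel
$$\frac{e^{-\omega|N-N'|}\mp e^{-\omega(N+N')}}{2\omega},\qquad\omega=\bar\sigma|f_0|.$$
The minus sign is for Dirichlet components.

For (M2), we consider only smooth $\phi$ that vanish near $T=-2R$. Solve the parabolic problem forward in $T$, with zero initial data and with $w=0$ at $N=H$. The solution is smooth and vanishes near $T=-2R$. Since $\operatorname{Re}V\ge0$, Kato's inequality gives $(2\partial_T-\partial_N^2)|w|\le|\phi|$. The function $(T+2R)\operatorname{sech}(N/R)$ has zero normal derivative at $N=0$, and
$$(2\partial_T-\partial_N^2)\big[(T+2R)\operatorname{sech}(N/R)\big]\ge\operatorname{sech}(N/R).$$

The explicit kernel in the first case, and the maximum principle in the second, give $\|w\|_0\le CR\|\phi\|_0$.

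*Step 2: derivatives.* Let $M=\|w\|_r$, and let $M_t$ be the same maximum taken over $\xi$-derivatives only. These derivatives preserve the boundary conditions. Differentiating the equation and applying Step 1 gives
$$M_t\le CR\big(\|\phi\|_r+2drD\Lambda^{-1}M_t\big),$$
so $M_t\le CR\|\phi\|_r$.

Solving the equation for $\partial_N^2w$ gives, for every $|\gamma|\le r-1$,
$$\cosh(N/R)\,|\partial^\gamma\partial_N^2w|\le\Lambda^{|\gamma|}\big(3\Lambda M+\|\phi\|_r\big).$$
This controls all derivatives of order at least two in $N$. For those of order one, use the inequality $|h'|\le2\Lambda\sup|h|+\Lambda^{-1}\sup|h''|$ on intervals of length $1/\Lambda$. Altogether $M\le C(M_t+M/\Lambda+\|\phi\|_r)$. Hence
$$\|\mathcal M^{-1}\phi\|_r\le CR\|\phi\|_r. \tag{14}$$

*Step 3: iteration.* Let $h$ equal $\chi_1(T)\chi_2(N)g$ on Dirichlet components, and $N$ times this on Neumann components. Here $\chi_1=0$ near $-2R$ and $\chi_1=1$ for $T\ge-R$, while $\chi_2=1$ near $0$ and $\chi_2=0$ for $N\ge2$. Set
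$$w_0=h-\mathcal M^{-1}\mathcal Mh,\qquad w_{j+1}=-\mathcal M^{-1}\mathcal Rw_j .$$
By (13) and (14), for $j\le L$,
$$\|w_j\|_{4L-2-2j}\le D^C(CR\Lambda^2\mu)^j\le D^Ce^{-3j}.$$
Moreover, $(\mathcal M+\mathcal R)\sum_{j\le L}w_j=\mathcal Rw_L$.

Finally, cut the sum off between $N=H-2$ and $N=H-1$. There $\cosh(N/R)\ge ce^{L^2}$, so the additional residual is at most $D^Ce^{-L^2}$. The result is polynomial in $\mathcal R$ and linear in $g$, and has all the stated properties. ∎

**Lemma 5 (computation).** *Suppose $\widehat{\mathcal L}$ and $g$ satisfy the hypotheses of Lemma 4. From the Taylor polynomial of $\varphi_y$ of degree $L+4$, one can compute in $D^C$ operations a function $w\in\mathcal G(L,D^C)$ that vanishes for $N\ge H$ and satisfies*
$$\|\widehat{\mathcal L}w\|_{C^s}+\|Bw-g\|_{C^s}\le D^Ce^{-2L}.$$

*Proof.* Replace $g$ and the coefficients of $\widehat{\mathcal L}$ by their Taylor polynomials of degree $L$, and call the results $g^\flat$ and $\mathcal L^\flat$. The error in $C^s(\Omega)$ is at most $CD(2/L)^L$. The coefficients involve at most four derivatives of $\varphi_y$, and are found by power-series arithmetic.

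Minimize, over polynomials $P$ of degree at most $D^C$,
$$\|\mathcal L^\flat P\|^2_{L^2(\Omega)}+\|BP-g^\flat\|^2_{L^2(\Omega\cap\{N=0\})}+\|P\|^2_{L^2(\Omega\cap\{N\ge H-1\})}+e^{-4L}\|P\|^2_{L^2(\Omega)} .$$
This amounts to a positive definite linear system of size $D^C$. Its entries are integrals of polynomials over boxes.

By Lemma 4 and (P2), the minimum is at most $D^Ce^{-4L}$. By (P1), the minimizer lies in $\mathcal G(L,D^C)$ and has residuals at most $D^Ce^{-2L}$ in $C^s$. Its $C^{s+2}$ norm on $N\ge H-1$ obeys the same bound. Cut it off between $H-1$ and $H$. ∎

The next lemma imposes no condition on the lateral sides of the box.

**Lemma 6 (uniqueness).** *Let $\mathcal M$ be a model operator with $|V|\le D$ on $\mathbb D$. Let $\mathcal R$ have size $\mu\le D^{-C}$, with $C$ large. Suppose $w\in\mathcal G(L,D)$ on $[-R/L,R/L]^{d-1}\times[0,LH]$, that $w=0$ at $N=LH$, and that*
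$$|(\mathcal M+\mathcal R)w|\le De^{-L},\qquad |Bw|\le De^{-L}.$$
*Then $\|w\|_{C^{s+2}}\le D^Ce^{-L}$ on $[-1,1]^{d-1}\times[0,LH]$.*

*Proof.* Approximate $w$ by a polynomial $P$ as in (P2). Subtract a polynomial that is affine in $N$, so that $BP=0$ and $P|_{N=LH}=0$ hold exactly. By (P1), this changes $P$ by at most $D^Ce^{-L}$ in $C^{s+2}$.

Let $\|\cdot\|$ denote the $L^2$ norm in $N$, and put $E(T)=\sup_{\xi'}\|P(T,\xi',\cdot)\|$. For any subinterval $I\ni T$ of length at least one, (P1) gives
$$\|\mathcal MP(T,\xi',\cdot)\|\le\mu D^C\sup_IE+D^Ce^{-L}. \tag{15}$$
By (P1) again, it suffices to show that $E\le D^Ce^{-L}$ on $[-1,1]$.

For (M1), we have $|\operatorname{Im}\langle\mathcal MP,P\rangle|=f_0^2\|P\|^2$. So $\|P\|\le4\|\mathcal MP\|$, and the claim follows from (15) by absorption.

For (M2), we use the Airy inequality
$$\int_0^\infty\big(|h'|^2+bN|h|^2\big)\,dN\ge c\,b^{2/3}\int_0^\infty|h|^2\,dN\qquad(b\ge0).$$
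It follows by scaling from the case $b=1$. That case follows from $\int_0^1|h|^2\le C\int_0^2|h'|^2+C\int_1^2|h|^2$. Taking the real part of $\langle\mathcal MP,P\rangle$, we obtain
$$\partial_T\|P\|^2+c\,b(T)^{2/3}\|P\|^2\le\|\mathcal MP\|\,\|P\|. \tag{16}$$

Let $\tau=L^{m+1}$ and $I=[T-\tau,T]$, where $-2L\tau\le T\le1$. The dilate of $I$ by a factor $CL$ about its centre contains $[-1,1]$. Since $\deg b\le m$ and $\max_{[-1,1]}b\ge c$, we get $\max_Ib\ge cL^{-m}$. By compactness of the unit sphere in the polynomials of degree at most $m$,
$$\int_Ib^{2/3}\ge c\tau\,(\max_Ib)^{2/3}\ge cL .$$
Integrating (16) over $I$ and using (15) gives
$$E(T)\le\big(e^{-cL}+\mu D^C\big)\sup_IE+D^Ce^{-L}\le e^{-1}\sup_{[T-\tau,T]}E+D^Ce^{-L}.$$
Iterate this $L$ times, starting from $T\in[-1,1]$, and use $E\le D^C$. ∎

## 5. Local solutions determine the true field

A *local solution of level $L$ at $y$* consists of an admissible scaling and a smooth function $w$ on $[-R,R]^{d-1}\times[0,\infty)$ with these properties:

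- $w=0$ for $N\ge H$;
- $\|\widehat{\mathcal L}w\|_{C^s}+\|Bw-g\|_{C^s}\le e^{-L}$;
- $w\in\mathcal G(L,L^{a_1})$ in types I and II, and $w\in\mathcal G(L,L^{a_3})$ in type III.

We fix the constants in the following order, each larger than its predecessors.

1. Choose $a_1$ to cover the derivative bounds in Lemmas 4 and 5 for $D=LH$. This choice does not involve $F$.
2. Choose $a_2$ so that the size $2L^C/F$ is small enough for Lemma 4 with $D=LH$, and for Lemma 6 with the value $D=L^{Ca_1}$ used below.
3. Choose $a_3$ to cover Lemmas 4 and 5 for $D=L^CF^2$.
4. Choose $a_4$ so that the size $L^CF^2L^{-a_4}$, which occurs in §6.2, is at most a quarter of that allowed in these applications of Lemma 4.
5. Choose $a_5$ so that $L^CF^2\sqrt\ell$ is equally small, is small enough for Lemma 6 with $D=L^{Ca_3}$, and meets the smallness requirements of §3. This is possible because $\ell\le k^{-1/(2m+1)}$.

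Finally take $L_0$, and then $k_0$, large. Under (10), Lemmas 4 and 5 both produce local solutions for every admissible scaling.

Let $A[w]$ be the value of the envelope at $y$ obtained by undoing the substitutions and using $w$ in place of the scattered field. Since $k^{-1}\partial_n=Z\partial_N$ and $k^{-1}\partial_x=k^{-1}S^{-1}\partial_\xi$, it is an affine function of $w(0)$ and $\nabla w(0)$ with bounded coefficients.

**Lemma 7 (compatibility).** *Let $w_1,w_2$ be local solutions at $y_1,y_2$, where $|y_1-y_2|\le1/k$. Suppose their levels lie in $[L,2L]$, and that these levels and $L$ satisfy (10). Then the corresponding functions $v_1,v_2$ satisfy*
$$\|v_1-v_2\|_{C^{s+2}}\le k^Ce^{-L/2}\quad\text{on }\{y\in\Gamma:|y-y_1|\le2/k\}\times[0,n_0].$$
*If $y_1=y_2$, then $|A[w_1]-A[w_2]|\le Ce^{-L/2}$.*

*Proof.* Types I and III cannot occur together. If the types differ, we may assume that the second is type II. We express $w_2$ in the variables of $w_1$.

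Let $\pi$ be the orthogonal projection onto $T_{y_2}\Gamma$. On a fixed complex ball,
$$\Phi_{y_2}^{-1}\Phi_{y_1}(x)=\pi x+O(1/k),\qquad \pi X(y_1)=X(y_2)+O(1/k).$$
By (7), $\ell(y_1)$ and $\ell(y_2)$ are comparable.

It follows that $S_2^{-1}\pi S_1$ is bounded. For the columns of $S_1$ of length $k^{-1/2}$, use $\|S_2^{-1}\|\le\sqrt k$. The column $l_1X(y_1)$, when present, is mapped to $(l_1/l_2,0,\dots,0)+o(1)$. So the transition map in $\xi$ is holomorphic with bounded derivative, and moves the origin by $O(k^{-1/2})$. It therefore maps $[-R/L,R/L]^{d-1}$ into the domain of $w_2$.

The normal variable is multiplied by $Z_2/Z_1$. This ratio lies in $[c,C]$, except for the pair of types (III, II), where it lies in $[c,L^{a_2+1}]$. So the transported $w_2$ vanishes for $N\ge LH$. The change of frame $U_1^{\mathsf T}U_2$ is bounded and holomorphic, and it preserves the Dirichlet and Neumann blocks.

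Both functions approximately solve the same problem. By (P3), their difference satisfies the hypotheses of Lemma 6. We take $D=L^{Ca_3}$ if the first type is III, and $D=L^{Ca_1}$ otherwise. Hence the difference is at most $e^{-L/2}$ in $C^{s+2}$ for $\xi\in[-1,1]^{d-1}$. This region contains all points within $3/k$ of either centre, and both claims follow. ∎

**Proposition 8 (principle of the local field).** *Under (10), every local solution $w$ of level $L$ at $y$ satisfies*
$$|A[w]-A(y)|\le Ce^{-L/4}.$$

*Proof.* Take a partition of unity $\chi_j$ on $\Gamma$ with bounded overlap, supported in balls of radius $1/(2k)$ about points $y_j$, and with $\|\chi_j\|_{C^{s+2}}\le k^C$. Choose a local solution $v_j$ of level $L$ at each $y_j$. Put $\tilde v=\sum_j\chi_jv_j$. This function vanishes for $n\ge n_0/2$.

On $\operatorname{supp}\chi_j$ we have $\tilde v=v_j+\sum_{j'}\chi_{j'}(v_{j'}-v_j)$. Lemma 7 therefore gives
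$$\|\mathcal L\tilde v\|_{C^s}+\|\mathcal B\tilde v-\mathcal Bv^s\|_{C^s}\le k^Ce^{-L/2}.$$
By (4), (10) and Lemma 1(a), $\|\tilde v-\theta v^s\|_{C^1}\le k^Ce^{-L/2}$. Applying Lemma 7 to $w$ and the nearby $v_j$ gives
$$|A[w]-A(y)|\le k^Ce^{-L/2}.$$
This proves the claim when $L\ge C_1\log k$, for a suitable $C_1$.

Otherwise, choose local solutions at $y$ of levels $2L,4L,\dots$, stopping at the first level that is at least $C_1\log k$. All these levels satisfy (10), because $k\ge(2C_1\log k)^{a_5}$ for $k\ge k_0$. By Lemma 7, consecutive values of $A[\cdot]$ differ by at most $C\exp(-2^jL/2)$. Sum over $j\ge0$ and apply the case already proved at the last level. ∎

## 6. Proofs of the theorems

### 6.1 Theorem C

Proposition 8 at level $L_0$ shows that $|A|\le C$. Put $\rho=|z(y)|/\delta(y)$. By (5), $ck^{1/3}|z|\le\rho\le\sqrt k$. It therefore suffices to prove $|A-A^{\rm PO}|\le C\rho^{-1/2}$ for large $\rho$.

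Take $L=\lceil4\log\rho\rceil$. Then (10) holds, and the standard scaling has type I or II. By Lemmas 3 and 4, there is a local solution that differs by at most $L^C/\rho$ in $C^1$ from the one for $\mathcal R=0$.

Near $N=0$, the latter is a multiple of $e^{-\bar\sigma|f_0|N}=e^{ik|z|\zeta}$. The boundary conditions show that at the centre its coefficient, in Cartesian components, is
$$-\Pi p-\operatorname{sgn}(z)\,\Pi^\perp p+O(\lambda).$$
Together with the phase, this is a wave with direction $X+|z|\nu$. Up to $O(\lambda)$, it is the reflected wave if $z<0$, and minus the incident wave if $z>0$. Derivatives of the remaining factors contribute $O(L^Ck^{-1/2})$ to the envelope.

Both $\lambda$ and $k^{-1/2}$ are at most $1/\rho$. Proposition 8 now gives $|A-A^{\rm PO}|\le L^C/\rho\le C\rho^{-1/2}$. ∎

### 6.2 Theorem A and the uniform bound in Theorem B, when $k\ge L^{a_5}$

For Theorem A, take $L=\lceil C\log(1/\varepsilon)\rceil$. Compute the standard scaling at $y$, compute $w$ by Lemma 5, and return $A[w]$. The cost is $L^C$, and Proposition 8 bounds the error by $\varepsilon$.

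For Theorem B, put $\vartheta=L^{-a_4}$ and $a=a_5+1$. Fix a grid cube that contains a point $\Theta_k(y_*)$. Freeze the type, the numbers $l$ and $Z$, and the model $\mathcal M$ of the standard scaling at $y_*$. Below, $\ell$ and $\delta$ are evaluated at $y_*$.

Let $\mathcal U\subset\mathbb C^{d+m}$ be the polydisc of radius $\vartheta$ about $\Theta_k(y_*)$. For a point $(\tilde y,t_0,\dots,t_{m-1})\in\mathcal U$, let $y$ be the image of $\tilde y$ under the holomorphic extension of the nearest-point projection onto $\Gamma$. Put
$$\hat z_j=k^{-1}\sinh t_j\quad(j<m),\qquad \hat z_m=z_m(y).$$
The change of variables gives relative control of these quantities:
$$|\hat z_j-z_j(y_*)|\le C\vartheta\,\big(|z_j(y_*)|+1/k\big)\qquad(j<m).$$
Also $|\hat z_m-z_m(y_*)|\le C\vartheta$. By (5), it follows that
$$|\hat z_0-z(y_*)|\le C\vartheta FZ,\qquad |\hat z_j-z_j(y_*)|\,\ell^j\le C\vartheta\delta\quad(1\le j\le m). \tag{17}$$

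Choose the frames analytically in the centre $y$. Then $Y$ and the coefficients in (9) extend holomorphically in $y$, with the same bounds. In types II and III, replace $f$ by
$$\hat f=f+Z^{-1}\sum_{j<m}\big(\hat z_j-z_j(y)\big)\,l^jT^j .$$
Make this replacement in (11), in the explicit factors $z=Zf$ of (9), and in $g$. In type I, put $\hat f=f$. This defines a local problem that depends holomorphically on the point of $\mathcal U$. At a point $\Theta_k(y)$ with $y\in\Gamma$, it is the true rescaled problem at $y$.

The expansion (12) remains valid for complex $y$. It holds for $\hat f$ with $\hat z_j$ in place of $z_j$. By (17), $\hat f$ differs on $2\mathbb D$ from the function $f$ at $y_*$ by at most $L^C(F\vartheta+\sqrt\ell)$. In type I this bound is immediate.

Thus the operator equals the frozen $\mathcal M$ plus a perturbation. Its size exceeds the bound in Lemma 3 by at most $L^CF^2(\vartheta+\sqrt\ell)$. Lemma 4 gives a holomorphic family $w$. So $A[w]$ is holomorphic on $\mathcal U$ and bounded there by $L^C$.

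If $y\in\Gamma$ and $\Theta_k(y)\in\mathcal U$, then (7) and (17) show that the frozen scaling is admissible at $y$. The corresponding $w$ is therefore a local solution, and $|A[w]-A(y)|\le Ce^{-L/4}$.

The grid cube has side at most $\vartheta/L$. On it, the Taylor polynomial of $A[w]$ of degree $L$ has error at most $L^C(C/L)^L$. This proves the uniform bound.

### 6.3 The same statements when $k_0\le k<L^{a_5}$

In this range we can afford to resolve the wavelength. Lemma 1(b) and Green's formula give $|u|\le k^C$ near $\Gamma$. After dilation by $k$, the field solves $(\Delta+1)u=0$, with a boundary and boundary conditions that are analytic uniformly in $k$. By analytic regularity, $u$ extends holomorphically to a complex $c/k$-neighbourhood of $\Gamma$, with bound $k^C\le L^C$.

The grid cubes have side at most $1/(kL)$. Taylor expansion in the variable $y$ alone therefore gives the uniform bound in Theorem B.

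For Theorem A we use fundamental solutions. Apply Green's formula for $u^s$ on the inner surface $\Gamma'=\{y-c_1\nu(y)/k\}$, with $c_1$ small. Split $\Gamma$ into $O(k^{d-1})$ analytic panels of diameter at most $c_2/k$, with $c_2\ll c_1$, by radial projection of a grid on the faces of a cube. Split $\Gamma'$ correspondingly.

On each panel of $\Gamma'$, use Gauss quadrature with $CL$ nodes per direction. The integrand is holomorphic and bounded by $L^C$ on a fixed complex dilate of the panel. So some combination $u_{\mathbf c}$ of monopoles and dipoles at these nodes, with coefficient vector $|\mathbf c|\le L^C$, approximates $u^s$ within $e^{-3L}$ on a complex $c/k$-neighbourhood of $\Gamma$.

Now choose $\mathbf c$ by least squares. Minimize $e^{-4L}|\mathbf c|^2$ plus the sum of the squared residuals of $pe^{ik\alpha\cdot x}+u_{\mathbf c}$ in (1). The residuals are taken at $CL$ Chebyshev nodes per direction on each panel of $\Gamma$. This costs $L^C$ operations.

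The minimizer has $|\mathbf c|\le L^C$ and nodal residuals at most $L^Ce^{-2L}$. Its residual is holomorphic and bounded by $L^C$ on a fixed complex dilate of each panel. Chebyshev interpolation and Markov's inequality therefore bound its $C^s(\Gamma)$ norm by $L^Ce^{-2L}$. Lemma 1(b), applied to $u_{\mathbf c}-u^s$, bounds the error in $A$ by $L^Ce^{-2L}$. This completes the proof of Theorem A. ∎

### 6.4 The $L^2$ bound in Theorem B

If $k\le e^{3mL}$, it follows from the uniform bound. So suppose $k>e^{3mL}$.

By Lemma 2, near each point some directional derivative of $z$ of order at most $m$ is bounded below. This holds uniformly in $\alpha$, by compactness. The one-dimensional sublevel-set estimate then gives $|\{|z|\le t\}|\le Ct^{1/m}$. Splitting $\Gamma$ at $|z|=k^{-1/6}$ and using Theorem C, we obtain
$$\|A-A^{\rm PO}\|_{L^2}\le Ck^{-1/(12m)}\le Ce^{-L/4}.$$

On each side of $\{z=0\}$, the function $A^{\rm PO}$ is the restriction of an analytic function that is independent of $k$. The map $\Theta_\kappa$ sends the two sides to opposite sides of a grid hyperplane. Taylor expansion in $y$ on each cube therefore approximates $A^{\rm PO}$ within $e^{-L}$ in $\mathcal V(e^{3mL},L)$. This proves the bound. The space used has dimension at most $L^C$ for every $k$, which gives the last assertion of Theorem B. ∎
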